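\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=3cm,top=2.5cm,right=3cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\hdeg}{\operatorname{\widehat{deg}}}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\htau}{\widehat{\tau}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\hc}{\widehat{c}}
\newcommand{\hd}{\widehat{d}}
\newcommand{\hch}{\widehat{\mathrm{ch}}}
\newcommand{\ol}{\overline}
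\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}

\begin{document}

\title[Boundedness of Hermitian vector bundles]{Boundedness of Hermitian vector bundles via elementary modifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue in Arakelov geometry of the boundedness theorem for semistable vector bundles. On a regular polarized arithmetic variety of any dimension, only finitely many vector bundles of a given rank, up to twist, carry a semistable Hermitian metric whose discriminant is below a given bound. We also extend the Bogomolov inequality for arithmetically semistable bundles from surfaces to all dimensions. As an application, the arithmetic discriminant has the Northcott property on generically stable bundles, with no hypothesis on their geometric Chern classes. The main tool is a nonnegative corrected discriminant, which controls a bundle at every place of the number field.
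\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of slope semistable vector bundles on a smooth polarized variety over a field rests on two results.
\begin{enumerate}[(G1)]
\item The discriminant of a semistable bundle is nonnegative in characteristic zero \cite{Bog}, and it is bounded below in terms of the rank in general \cite{Lan04}.
\item Semistable bundles with fixed rank and determinant and with bounded discriminant form a bounded family \cite{Mar, Lan04}.
\end{enumerate}
Over a finite field, (G2) says that there are finitely many such bundles. This paper concerns the corresponding finiteness problem over the ring of integers of a number field $K$.

Let $X$ be an arithmetic variety over $\cO_K$ whose generic fiber has dimension $n \geq 1$, and let $\ol H$ be an arithmetically ample Hermitian line bundle. A Hermitian vector bundle $\ol E = (E,h)$ of rank $r$ has a slope and a discriminant
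\[
\hmu(\ol E) = \frac{1}{r}\, \hc_1(\ol E) \cdot \ol H^{n}, \qquad
\hD(\ol E) = \big(2r\, \hc_2(\ol E) - (r-1)\, \hc_1(\ol E)^2\big) \cdot \ol H^{n-1}.
\]
Let $\hmu_{\max}(\ol E)$ be the largest slope of a saturated subsheaf with the induced metric, and set $\hI(\ol E) = \hmu_{\max}(\ol E) - \hmu(\ol E)$. One calls $\ol E$ \emph{semistable} if $\hI(\ol E) = 0$. Precise definitions are given in Section \ref{sec:prelim}. Our main result is the arithmetic form of (G2).

\begin{thm}[= Theorem \ref{thm:finite}] \label{thm:A}
Suppose that $X$ is regular. Fix an integer $r \geq 1$ and a real number $c$. Up to isomorphism and tensoring with line bundles, there are only finitely many vector bundles $E$ of rank $r$ on $X$ that admit a Hermitian metric with
\[
\hI(\ol E) \leq c \qquad \text{and} \qquad \hD(\ol E) \leq c.
\]
\end{thm}

Nothing is assumed about the curvature of the metric, about the stability of the generic or the special fibers, or about the Chern classes of the generic fiber. The proof begins with the arithmetic form of (G1), which does not require $X$ to be regular.

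\begin{thm}[= Theorem \ref{thm:bog}] \label{thm:B}
Every Hermitian vector bundle $\ol E$ of rank $r$ on $X$ satisfies
\[
\ol H^{n+1} \cdot \hD(\ol E) + 2r^3\, \hI(\ol E)^2 \geq 0.
\]
In particular, $\hD(\ol E) \geq 0$ if $\ol E$ is semistable.
\end{thm}

When the generic fiber is stable, the discriminant alone controls $\hI$. This gives a Northcott property that holds across all components of the moduli space at once.

\begin{thm}[= Theorem \ref{thm:northcott}] \label{thm:C}
Suppose that $X$ is regular, and fix $r$ and $c$. Up to isomorphism and tensoring with line bundles, there are only finitely many vector bundles $E$ of rank $r$ on $X$ such that $E_K$ is slope stable and $\hD(E,h) \leq c$ for some metric $h$.
\end{thm}

\subsection{Boundedness place by place}

The discriminant of a Hermitian bundle with unstable generic fiber can be negative. We add to it a linear combination of the arithmetic degrees of the steps in the Harder--Narasimhan filtration of the generic fiber. The resulting \emph{corrected discriminant} $\Phi$ (Definition \ref{defn:phi}) is nonnegative for every integral model and every metric, and it is bounded above under the hypotheses of Theorem \ref{thm:A}. So no change of the model or of the metric can lower $\Phi$ by more than a fixed amount. We use this in two ways.
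\begin{enumerate}
\item At a prime $\fp$, an elementary modification along a very negative quotient of $E|_{X_\fp}$ would lower $\Phi$ too much. It follows that the reductions of our bundles at all primes lie in a single bounded family.
\item At an archimedean place, Donaldson's heat flow lowers $\Phi$ quickly as long as the mean curvature is large. It follows that the mean curvature is uniformly bounded after flowing for one unit of time.
\end{enumerate}
The first step uses the modifications of Langton \cite{Langton}. Playing an elementary modification against a Bogomolov inequality is the device behind the restriction theorem \cite[Thm.~5.2]{Lan04}.

By (2), a sequence of our bundles has a subsequence whose curvature concentrates only along a set of real codimension four. We choose an arithmetic surface mapping to $X$ whose complex points avoid this set, and we prove that $\hD$ and $\hI$ remain bounded on it (Theorem \ref{thm:restriction}). On that surface, the arithmetic Riemann--Roch theorem and Minkowski's theorem produce generators of bounded norm.

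\subsection{Comparison with earlier work}

In relative dimension zero, semistability is the notion of Stuhler and Grayson \cite{Stu, Gra}, and boundedness is part of classical reduction theory. The inequality $\hD \geq 0$ for bundles with \emph{semistable generic fiber} was proved on arithmetic surfaces by Miyaoka, Moriwaki and Soul\'e \cite{Mor94a, Sou94, Sou97}, and in all dimensions by Moriwaki \cite{Mor95}. We use this result as an input. The relation between $\hD$ and Donaldson's functional is also central to those papers.

Moriwaki treated \emph{arithmetically} semistable bundles on arithmetic surfaces in \cite{Mor94b}, which contains the last assertion of Theorem \ref{thm:B} for $n=1$. Our deduction of Theorem \ref{thm:B} from the Hodge index theorem follows the pattern of that paper and of \cite[Thm.~5.1]{Lan04}. Moriwaki also proved that a fixed Hermitian sheaf has finitely many saturated subsheaves of degree bounded below \cite{Mor06}. That is the arithmetic form of Grothendieck's lemma, in which the ambient sheaf does not vary.

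Heights on GIT quotients were studied by Bost, Zhang and Gasbarri \cite{Bost, Zha, Gas}, and \cite{Gas} considers the moduli space of bundles on a curve. The case $n=1$ of Theorem \ref{thm:C} is close to this circle of ideas. However, a height on a coarse moduli space cannot give Theorem \ref{thm:A}, even for $n=1$. It does not apply to unstable generic fibers, and it does not see extension classes (Example \ref{ex:extensions}). We are not aware of an earlier proof of Theorem \ref{thm:A} in any positive relative dimension, or of Theorems \ref{thm:B} and \ref{thm:C} for $n \geq 2$.

\begin{remark}
The proof of Theorem \ref{thm:A} uses compactness, and it gives no estimate for the number of bundles. We do not treat sheaves that fail to be locally free.
\end{remark}

\section{Preliminaries} \label{sec:prelim}

\subsection{Notation}

Set $S = \Spec \cO_K$. An \emph{arithmetic variety} is a normal integral scheme $X$, projective and flat over $S$, such that $X_K$ is smooth and geometrically connected of dimension $n \geq 1$. We write $\eta$ for its generic point, and $X(\bC) = \bigsqcup_{v : K \to \bC} X_v$. Hermitian metrics are smooth and invariant under complex conjugation.

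A \emph{polarization} is a Hermitian line bundle $\ol H$ such that $H$ is ample, $\omega = c_1(\ol H)$ is a K\"ahler form, and some power of $H$ is generated by sections of supremum norm less than $1$. We fix one. Replacing it with a power only rescales our invariants, so we assume that $H$ is very ample. We write $E(m) = E \otimes H^{m}$, $d = H_K^n$ and $\hd = \ol H^{n+1} > 0$.

A \emph{modification} of $X$ is a birational morphism of arithmetic varieties $X' \to X$. We usually omit pullbacks from the notation. Arithmetic characteristic numbers are defined without regularity hypotheses \cite[\S 2]{GS92}, and they do not change under modifications. If $s$ is a nonzero rational section of a Hermitian line bundle $\ol L$ on a modification, then
\begin{equation} \label{eq:section}
\hc_1(\ol L) \cdot \ol H^n = h_{\ol H}(\operatorname{div} s) - \int_{X(\bC)} \log |s| \; \omega^n .
\end{equation}
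The height $h_{\ol H}$ is nonnegative on effective divisors, and it vanishes on divisors contracted by $X' \to X$. For a divisor $D$ over a prime $\fp$ it equals $(D \cdot H^n) \log \mathrm{N}\fp$. See \cite{BGS, MorBook}.

Let $\ol T$ be the trivial line bundle with $|1| = e^{-1/[K:\bQ]}$. Intersecting with $\ol T$ computes intersection numbers on $X_K$, and $\ol T^2 = 0$. For small $\epsilon > 0$, the class $\ol H - \epsilon \ol T$ is again a polarization.

\subsection{Slopes and Harder--Narasimhan filtrations}

Let $\ol E$ be a Hermitian vector bundle on a modification of $X$. Any finite collection of subspaces of $E_\eta$ extends to a collection of subbundles on a further modification. To see this, take the closure in a product of Grassmann bundles, resolve the generic fiber, and normalize. Subbundles and their quotients always carry the induced metrics.

\begin{defn}
For a subspace $W \subset E_\eta$ with associated Hermitian subbundle $\ol W$, set
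\[
\deg W = c_1(W_K) \cdot H_K^{n-1}, \qquad \hdeg W = \hc_1(\ol W) \cdot \ol H^n .
\]
Dividing by $\dim W$ gives the slopes $\mu(W)$ and $\hmu(W)$. We set
\[
\hI(\ol E) = \sup_{W \neq 0} \hmu(W) - \hmu(\ol E), \qquad
\hD(\ol E) = \big( \hc_1(\ol E)^2 - 2r\, \hch_2(\ol E) \big) \cdot \ol H^{n-1}.
\]
We call $\ol E$ \emph{semistable} if $\hI(\ol E)=0$. We call it \emph{generically semistable} (resp. \emph{generically stable}) if $\mu(W) \leq \mu(E)$ (resp. $\mu(W)<\mu(E)$) for all $0 \neq W \subsetneq E_\eta$.
\end{defn}

Both $\hI$ and $\hD$ are unchanged by tensoring with a Hermitian line bundle. By \eqref{eq:section}, if a map of Hermitian bundles is generically bijective and has norm at most $1$, then the degree of the source is at most that of the target. Applied to $W_1/(W_1 \cap W_2) \to (W_1+W_2)/W_2$, this gives
\begin{equation} \label{eq:super}
\hdeg (W_1+W_2) + \hdeg (W_1 \cap W_2) \geq \hdeg W_1 + \hdeg W_2 .
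\end{equation}
It also shows that $\hmu_{\max}$ of a filtered bundle is at most the largest $\hmu_{\max}$ of its graded pieces. Finally, $\hdeg W$ is bounded above, as one sees by embedding $E$ in a sum of line bundles. The same statements hold for $\deg$.

\begin{lemma}[cf. \cite{Mor06, BC}]
For each of $\mu$ and $\hmu$, the space $E_\eta$ has a canonical filtration whose graded pieces are semistable for that slope and have strictly decreasing slopes.
\end{lemma}
\begin{proof}
Let $\lambda$ be the supremum of the slopes of nonzero subspaces, and let $\rho$ be the largest dimension in which slopes approach $\lambda$. Suppose that $W_1 \neq W_2$ have dimension $\rho$ and slope greater than $\lambda - \epsilon$. By \eqref{eq:super}, $W_1+W_2$ has slope greater than $\lambda - 2\epsilon$. For small $\epsilon$ this contradicts the choice of $\rho$. Hence $\lambda$ is attained by a unique subspace of dimension $\rho$, and every larger subspace has smaller slope. Now apply induction to the quotient.
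\end{proof}

We call these the \emph{generic} and the \emph{arithmetic} HN filtrations. We write $I(E)$ for the difference between the first and the last slope in the generic HN filtration.

\subsection{Results from Arakelov geometry}

In (A1) and (A2), the bundles live on any modification of $X$.
\begin{enumerate}[({A}1)]
\item For an exact sequence $0 \to \ol E_1 \to \ol E \to \ol E_2 \to 0$ with induced metrics, $\hc_1$ is additive and
\[
\big(\hch_2(\ol E_1) + \hch_2(\ol E_2) - \hch_2(\ol E)\big) \cdot \ol H^{n-1} \geq 0 .
\]
The left side is a positive constant times the squared $L^2$ norm of the second fundamental form. This is the formula for the Bott--Chern form in degree two; see \cite{GS90, Mor94a, Sou94}.
\item (Hodge index theorem \cite{Mor96}, \cite[Thm.~1.3]{YZ}.) If $\ol L$ is a Hermitian $\bQ$-line bundle with $L_K \cdot H_K^{n-1} = 0$, then $\hc_1(\ol L)^2 \cdot \ol H^{n-1} \leq 0$.
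\item (Moriwaki \cite{Mor95}, \cite[Ch.~8]{MorBook}.) If $\ol E$ is a Hermitian vector bundle on the polarized arithmetic variety $X$ itself, and $E_{\ol K}$ is slope semistable, then $\hD(\ol E) \geq 0$.
\item Let $M(h)$ be the trace-free part of $\sqrt{-1}\,\Lambda_\omega F_h$, where $F_h$ is the curvature of a metric $h$ on a bundle $E$ on $X$. If $h_t$ is a path of metrics with constant determinant, then
\[
\frac{d}{dt} \hD(E,h_t) = \kappa \int_{X(\bC)} \tr\big(M(h_t)\, h_t^{-1} \dot h_t\big)\, \omega^n
\]
for a constant $\kappa = \kappa(n,r) > 0$. Thus differences of $\hD$ are given by Donaldson's functional \cite{Don, GS90, Mor95}. In particular, if $h = h' e^{s}$ with $\tr s = 0$, then $|\hD(E,h) - \hD(E,h')|$ is bounded in terms of the supremum norms of $s$, $\bar\partial s$ and $F_{h'}$ \cite[\S 5]{Sim}.
\end{enumerate}

\subsection{Bounded families}

We call a set of vector bundles on $X$ \emph{fiberwise bounded} if their restrictions to the geometric fibers of $X \to S$ form a bounded family over $S$. This property is preserved by duals, tensor products, exterior powers and pullback along a fixed morphism. For such a set there is an $m$ such that every $E(m)$ is globally generated and has no higher cohomology. Moreover, the Chern numbers of its members on a fixed vertical cycle take finitely many values.

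For a sheaf $Q$ on a fiber of $X \to S$, write
\[
\chi(Q(m)) = \alpha(Q) \frac{m^n}{n!} + \beta(Q) \frac{m^{n-1}}{(n-1)!} + \cdots .
\]
We will use the following results.
\begin{enumerate}[(B1)]
\item (\cite{Mar}, \cite[Thm.~4.4]{Lan04}, \cite{Lan06}.) Vector bundles on $X_{\ol K}$ with fixed rank and determinant form a bounded family if $\mu_{\max}$ and, for $n \geq 2$, the number $\Delta = (2rc_2 - (r-1)c_1^2)\cdot H^{n-2}$ are bounded above. Pure $n$-dimensional sheaves on the geometric fibers of $X \to S$ with fixed Hilbert polynomial form a bounded family over $S$ if $\beta/\alpha$ is bounded above on their nonzero subsheaves.
\item (Grothendieck; see \cite[Lemma 1.7.9]{HL}.) In a bounded family of torsion-free sheaves on $X_{\ol K}$, the saturated subsheaves with slope bounded below form a bounded family.
\item (\cite[Thm.~5.2]{Lan04}.) Let $G$ be a slope stable torsion-free sheaf on a smooth projective variety of dimension at least two over $\ol K$, with $H$ very ample. There is an $a_0$, depending only on the degree of the variety and on the rank and discriminant of $G$, with the following property. If $a \geq a_0$, the divisor $D \in |aH|$ is smooth and $G|_D$ is torsion-free, then $G|_D$ is slope stable.
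\end{enumerate}

\subsection{Results from gauge theory}

Both statements concern holomorphic vector bundles on a fixed compact K\"ahler manifold of dimension $n$.
\begin{enumerate}[(U1)]
\item (\cite{Don}, \cite[\S 6]{Sim}.) The equation $h_t^{-1}\dot h_t = -M(h_t)$ has a unique smooth solution for all $t \geq 0$, for any initial metric. It preserves $\det h_t$, and $|M(h_t)|^2$ is a subsolution of the scalar heat equation. This is Donaldson's flow up to a conformal factor.
\item (Uhlenbeck \cite{Uhl}, \cite[Thm.~5.2]{UY}; see also \cite[\S 2]{Sib}.) Let $p < \infty$. Consider a sequence of integrable unitary connections on a fixed smooth Hermitian bundle, with $\|F\|_{L^2}$ and $\|\Lambda_\omega F\|_{L^\infty}$ bounded. After passing to a subsequence, there is a closed set $Z$ of Hausdorff dimension at most $2n-4$, empty if $n=1$, with the following property. Every point outside $Z$ has a neighborhood on which the connection matrices, in suitable unitary frames, are bounded in $W^{1,p}$.
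\end{enumerate}

\section{The corrected discriminant} \label{sec:phi}

In this section we define the functional $\Phi$ and prove Theorem \ref{thm:B}. Throughout, $\ol E$ is a Hermitian vector bundle of rank $r$ on a modification of $X$.

\subsection{The discriminant of a filtered bundle}

Let $0 = W_0 \subsetneq \cdots \subsetneq W_l = E_\eta$ be a filtration, with graded pieces $\ol G_k$ of rank $r_k$. Put $\mu_k = \mu(G_k) - \mu(E)$ and $\hmu_k = \hmu(\ol G_k) - \hmu(\ol E)$. For any subspace $W$, put
\[
\tau(W) = \deg W - \dim W \cdot \mu(E), \qquad \htau(W) = \hdeg W - \dim W \cdot \hmu(\ol E).
\]
Summation by parts gives
\begin{equation} \label{eq:parts}
\sum_{k=1}^l r_k \mu_k \hmu_k = \sum_{k=1}^{l-1} (\mu_k - \mu_{k+1})\, \htau(W_k) = \sum_{k=1}^{l-1} (\hmu_k - \hmu_{k+1})\, \tau(W_k).
\end{equation}

\begin{prop} \label{prop:filtered}
For every filtration we have
\[
\frac{\hD(\ol E)}{r} + \frac{2}{d} \sum_k r_k \mu_k \hmu_k \; \geq \; \sum_k \frac{\hD(\ol G_k)}{r_k} + \frac{\hd}{d^2} \sum_k r_k \mu_k^2 .
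\]
\end{prop}
\begin{proof}
Set $\xi_k = \hc_1(\ol G_k)/r_k - \hc_1(\ol E)/r$. Since $\sum r_k \xi_k = 0$, we have
\[
\sum_k \hc_1(\ol G_k)^2/r_k = \hc_1(\ol E)^2/r + \sum_k r_k \xi_k^2.
\]
Together with (A1), this gives
\[
\frac{\hD(\ol E)}{r} \geq \sum_k \frac{\hD(\ol G_k)}{r_k} - \sum_k r_k\, \xi_k^2 \cdot \ol H^{n-1}.
\]
The class $\xi_k - (\mu_k/d) \ol H$ has degree zero on the generic fiber. Applying (A2) to it yields $\xi_k^2 \cdot \ol H^{n-1} \leq 2\mu_k \hmu_k/d - \hd \mu_k^2/d^2$.
\end{proof}

The pullback of $\ol H$ to a modification need not be a polarization, so we need a small extension of (A3).

\begin{prop} \label{prop:gss}
If $\ol E$ is generically semistable, then $\hD(\ol E) \geq 0$.
\end{prop}
\begin{proof}
A finite extension of $K$ multiplies $\hD$ by its degree. It preserves generic semistability, because the generic HN filtration is canonical. After such an extension there is a filtration with all $\mu_k = 0$ whose graded pieces are stable over $\ol K$. By Proposition \ref{prop:filtered}, we may assume that $E$ itself is stable over $\ol K$.

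Choose a polarization $\ol A$ of the modification on which $\ol E$ is defined. Embedding $E$ in a sum of line bundles shows that the numbers $c_1(G) \cdot H^{j} A^{n-1-j}$ are bounded above as $G$ ranges over the subsheaves of $E_{\ol K}$. If $0 < \operatorname{rk} G < r$, then $\mu(G) \leq \mu(E) - 1/r^2$. Hence $E_{\ol K}$ is stable with respect to $mH + A$ for $m \gg 0$. Apply (A3) to the polarization $m \ol H + \ol A$, divide by $m^{n-1}$, and let $m \to \infty$.
\end{proof}

\subsection{The Bogomolov inequality}

\begin{defn} \label{defn:phi}
Let $W_\bullet$ be the generic HN filtration. The \emph{corrected discriminant} of $\ol E$ is
\[
\Phi(\ol E) = \frac{\hD(\ol E)}{r} + \frac{2}{d} \sum_{k=1}^{l-1} (\mu_k - \mu_{k+1})\, \htau(W_k).
\]
\end{defn}

The filtration and the coefficients $\mu_k - \mu_{k+1}$ depend only on $E_K$. The coefficients are at least $1/r^2$, and their sum is $I(E)$.

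\begin{thm} \label{thm:bog}
Let $\ol G_k$ be the graded pieces of the generic HN filtration. Then $\hD(\ol G_k) \geq 0$, and
\begin{equation} \label{eq:phi}
\sum_k \frac{\hD(\ol G_k)}{r_k} + \frac{\hd}{2d^2}\, I(E)^2 \;\leq\; \Phi(\ol E) \;\leq\; \frac{\hD(\ol E)}{r} + \frac{2r}{d}\, I(E)\, \hI(\ol E).
\end{equation}
In particular $\Phi(\ol E) \geq 0$ and $\hd \, \hD(\ol E) + 2r^3 \hI(\ol E)^2 \geq 0$.
\end{thm}
\begin{proof}
The first assertion is Proposition \ref{prop:gss}. The lower bound for $\Phi$ follows from Proposition \ref{prop:filtered} and \eqref{eq:parts}, because $\sum r_k \mu_k^2 \geq I(E)^2/2$. The upper bound follows from $\htau(W_k) \leq r \hI(\ol E)$. For the last inequality, note that the minimum of $\hd x^2/(2d^2) - 2r \hI x/d$ over real $x$ is $-2r^2 \hI^2/\hd$.
\end{proof}

We can now apply Proposition \ref{prop:filtered} to the other HN filtration.

\begin{coroll} \label{cor:gaps}
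Suppose that $\ol E$ is generically semistable, and let $W_\bullet$ be its arithmetic HN filtration. Then
\[
\sum_{k \,:\, \tau(W_k) \neq 0} (\hmu_k - \hmu_{k+1}) \leq \frac{d}{2}\, \hD(\ol E).
\]
If $\ol E$ is generically stable, then $\hI(\ol E) \leq \frac d2 \hD(\ol E)$.
\end{coroll}
\begin{proof}
The graded pieces are semistable, so their discriminants are nonnegative by Theorem \ref{thm:bog}. Proposition \ref{prop:filtered} and \eqref{eq:parts} give
\[
\sum_k (\hmu_k - \hmu_{k+1}) \big(-\tau(W_k)\big) \leq \frac{d}{2r}\, \hD(\ol E).
\]
Each $-\tau(W_k)$ lies in $\frac1r \bZ_{\geq 0}$, which proves the first claim. In the stable case none of these numbers vanishes for $0<k<l$, and $\hI(\ol E) = \hmu_1 \leq \hmu_1 - \hmu_l$.
\end{proof}

\section{Boundedness at each place} \label{sec:places}

From now on $X$ is regular. Fix $r$ and a Hermitian line bundle $\ol N$ on $X$. Let $\cS(c)$ be the set of Hermitian vector bundles of rank $r$ on $X$ with
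\[
\det \ol E \cong \ol N, \qquad \hI(\ol E) \leq c, \qquad \hD(\ol E) \leq c .
\]
In this section we bound the members of $\cS(c)$ on the generic fiber, on the special fibers, and on $X(\bC)$. All bounds depend only on $X$, $\ol H$, $\ol N$, $r$ and $c$.

\subsection{The generic fiber}

\begin{prop} \label{prop:generic}
The functions $I$ and $\Phi$ are bounded on $\cS(c)$, and the generic fibers of the members of $\cS(c)$ form a bounded family.
\end{prop}
\begin{proof}
The two sides of \eqref{eq:phi} are respectively quadratic and linear in $I(E)$. So $I$ is bounded, and then so is $\Phi$.

Suppose that $n \geq 2$. Fix $\epsilon>0$ such that $\ol H - \epsilon \ol T$ is a polarization. Passing to this polarization replaces $\hD(\ol E)$ with $\hD(\ol E) - (n-1)\epsilon \Delta(E_K)$, and $\hmu_k$ with $\hmu_k - n \epsilon \mu_k$. The new corrected discriminant is nonnegative, so
\[
0 \leq \Phi(\ol E) - \frac{(n-1)\epsilon}{r} \Delta(E_K) - \frac{2n\epsilon}{d} \sum_k r_k \mu_k^2 .
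\]
Hence $\Delta(E_K)$ is bounded above. For every $n$, we conclude by (B1).
\end{proof}

\subsection{The finite places}

\begin{prop} \label{prop:finiteplaces}
The set $\cS(c)$ is fiberwise bounded.
\end{prop}
\begin{proof}
Let $\ol E \in \cS(c)$, let $\fp$ be a prime of norm $q$, and let $Q$ be a pure $n$-dimensional quotient of $E|_{X_\fp}$. We claim that $\beta(Q)$ is bounded below, independently of $\ol E$, $\fp$ and $Q$.

\smallskip
\noindent\textit{The modification.}
Set $E_1 = \ker(E \to Q)$. At a point of codimension at most two in the regular scheme $X$, the pure sheaf $Q$ has projective dimension at most one. So $E_1$ is locally free outside a closed subset $B \subset X_\fp$ of codimension at least three in $X$.

Let $\pi : X' \to X$ be the normalized closure of $X \setminus B$ in the Grassmannian of rank $r$ quotients of $E_1$. The image $E'$ of $\pi^* E_1 \to \pi^* E$ is a vector bundle, and
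\[
\fp \cdot \pi^* E \subset E' \subset \pi^* E.
\]
It has the same generic fiber as $E$, and we give it the same metric. For every subspace $W \subset E_\eta$, the determinants of the corresponding subbundles of $E'$ and $E$ differ by an effective divisor that is at most $r$ times the fiber over $\fp$. By \eqref{eq:section}, the two values of $\hdeg W$ differ by at most $rd \log q$.

\smallskip
\noindent\textit{The change in the discriminant.}
The difference $\hch(\pi^* \ol E) - \hch(\ol E')$ is given by the localized Chern character of the complex $E' \to \pi^* E$, which is supported on $X'_\fp$; see \cite[\S 2]{GS92} and \cite[\S\S 18.1, 20.1]{Ful}. Over $X \setminus B$ this complex resolves $Q$. Since $\dim B \leq n-2$, classes supported over $B$ contribute nothing after intersection with $H^{n-1}$. Writing $[Q]$ for the divisor of $Q$, we obtain
\[
\frac{\hD(\ol E') - \hD(\ol E)}{r} = \Big( \frac{[Q]^2 - 2\, c_1(N) \cdot [Q]}{r} + 2\, \mathrm{ch}_2(Q) \Big) \cdot H^{n-1} \, \log q ,
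\]
where degrees are taken over the residue field. By Riemann--Roch,
\[
\mathrm{ch}_2(Q) \cdot H^{n-1} = \beta(Q) + \tfrac12\, c_1(\omega_{X/S}) \cdot [Q] \cdot H^{n-1}.
\]
We have $0 \leq [Q] \leq r [X_\fp]$. If $X_\fp$ is integral, then $[Q]$ is a multiple of the fiber, and the intersection numbers involving $[Q]$ depend only on that multiple. Over the finitely many remaining primes there are finitely many possibilities for $[Q]$. So the right side of the first formula is $(2\beta(Q) + O(1)) \log q$.

\smallskip
\noindent\textit{Conclusion.}
Since $I(E)$ is bounded, these estimates and Theorem \ref{thm:bog} give
\[
0 \leq \Phi(\ol E') = \Phi(\ol E) + \big(2 \beta(Q) + O(1)\big) \log q .
\]
The claim follows, because $\Phi(\ol E)$ is bounded and $q \geq 2$.

The sheaves $E|_{X_\fp}$ are pure. By flatness and Proposition \ref{prop:generic}, they have finitely many Hilbert polynomials. The claim therefore bounds $\beta/\alpha$ from above on their subsheaves. This bound persists on geometric fibers, because Harder--Narasimhan filtrations commute with field extension. Now apply (B1).
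\end{proof}

\subsection{The archimedean places}

\begin{prop} \label{prop:flow}
There is a constant $c'$ with the following property. For every $(E,h) \in \cS(c)$, there is a metric $h_1$ such that $(E,h_1) \in \cS(c')$ and $\sup |M(h_1)| \leq c'$.
\end{prop}
\begin{proof}
Let $h_t$ be the flow of (U1) with $h_0 = h$. By uniqueness it is invariant under complex conjugation. Set $m(t) = \|M(h_t)\|_{L^2}$. By (A4), the derivative of $\hD(E,h_t)$ is $-\kappa\, m(t)^2$. If $P_W$ denotes the orthogonal projection onto a subspace $W$, then \eqref{eq:section} gives
\begin{equation} \label{eq:degflow}
\Big| \frac{d}{dt} \hdeg W \Big| = \frac12 \Big| \int_{X(\bC)} \tr \big(P_W M(h_t)\big)\, \omega^n \Big| = O(m(t)),
\end{equation}
uniformly in $W$. Since $I(E)$ is bounded, it follows that
\[
\frac{d}{dt} \Phi(E,h_t) \leq -\frac{\kappa}{r}\, m(t)^2 + O(m(t)) \leq -\frac{\kappa}{2r}\, m(t)^2 + O(1).
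\]
Now $\Phi(E,h_0)$ is bounded and $\Phi(E,h_1) \geq 0$. Hence $\int_0^1 m(t)^2\, dt$ is bounded.

By \eqref{eq:degflow}, $\hI(E,h_1)$ is bounded, and we know that $\hD(E,h_1) \leq c$. There is also a time $t_0 \in [0,\frac12]$ at which $m(t_0)$ is bounded. The function $|M(h_t)|^2$ is a subsolution of the heat equation, and the heat kernel is bounded for times in $[\frac12,1]$. Therefore $\sup |M(h_1)|^2 = O(m(t_0)^2)$.
\end{proof}

\section{Restriction to an arithmetic surface} \label{sec:restriction}

In this section we transfer the bounds of Section \ref{sec:places} to an arithmetic surface. We first describe the structure that we will obtain there.

\begin{defn}
A set of Hermitian holomorphic bundles of bounded rank on a compact Riemann surface is \emph{tame} if there is a fixed finite cover by discs with the following property. On each disc, every member has a holomorphic frame whose Gram matrix and inverse Gram matrix are uniformly bounded in $C^1$.

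Let $Y$ be a regular modification of a polarized arithmetic surface. A sequence of Hermitian bundles of fixed rank on $Y$ is \emph{controlled} if the Hermitian determinant is fixed, $\hD$ and $\hI$ are bounded above, and the sequence is fiberwise bounded and tame on $Y(\bC)$.
\end{defn}

A set of bundles is tame as soon as it has local unitary frames in which the operators $\bar\partial + A$ have $A$ uniformly bounded in some H\"older space $C^\gamma$. Indeed, let $\mathcal{C}$ be the Cauchy transform on a sufficiently small disc. The contraction principle solves $g = 1 - \mathcal{C}(Ag)$ with $|g-1| \leq \frac12$, and $g$ is bounded in $C^{1,\gamma}$. The columns of $g$ form the required frame.

For the rest of the section, $(\ol E_i)$ is a sequence in $\cS(c)$ with $\sup |M(h_i)| \leq c$. The determinant is fixed, so $\Lambda_\omega F_{h_i}$ is uniformly bounded. By Proposition \ref{prop:generic}, we may pass to a subsequence with constant underlying smooth bundle. The Chern--Weil formula then bounds $\|F_{h_i}\|_{L^2}$. We pass to a further subsequence as in (U2), with $p = 4n+2$, and let $Z \subset X(\bC)$ be the exceptional set. Note that $W^{1,p} \subset C^{\gamma}$ for some $\gamma>0$.

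\begin{thm} \label{thm:restriction}
Suppose that $K$ is totally imaginary. After passing to a subsequence, there is a morphism $f : Y \to X$, from a regular modification of a polarized arithmetic surface, such that:
\begin{enumerate}[(a)]
\item the sequence $f^* \ol E_i$ is controlled;
\item for each $i$, the bundles $E_{i'}$ with $f^* E_{i'} \cong f^* E_i$ fall into finitely many isomorphism classes.
\end{enumerate}
\end{thm}

If $n=1$, then $Z$ is empty and we can take $Y = X$. We assume from now on that $n \geq 2$.

\subsection{Pl\"ucker sections}

Let $W \subset E_{i,\eta}$ be a subspace of dimension $j \geq 1$ with $\mu(W) \geq \mu(E_i)$. The line $\Lambda^j W$ determines a saturated rank one subsheaf $L_W \subset \Lambda^j E_i$, which is invertible because $X$ is regular. The inclusion is a section
\[
\sigma_W \in H^0(X, \Lambda^j E_i \otimes L_W^{-1})
\]
that vanishes along no divisor.

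By (B2), the sheaves $L_W$ have finitely many Hilbert polynomials as $i$ and $W$ vary. The quotients $\Lambda^j E_i / L_W$ are torsion-free, and hence flat over $S$. Since Quot schemes are of finite type, Proposition \ref{prop:finiteplaces} implies that the $L_W$ are fiberwise bounded.

We give $L_W$ the metric with harmonic curvature for which $\sup |\sigma_W| = 1$ on each $X_v$. Only finitely many curvature forms occur. By \eqref{eq:section},
\begin{equation} \label{eq:LW}
\hc_1(\ol L_W) \cdot \ol H^n \leq \hdeg W \leq O(1).
\end{equation}

\begin{lemma} \label{lemma:opens}
There are $\delta > 0$ and, for each $v$, a finite collection $\mathcal U_v$ of nonempty open subsets of $X_v$ such that every $\sigma_W$ satisfies $|\sigma_W| \geq \delta$ on some member of $\mathcal U_v$.
\end{lemma}
\begin{proof}
The mean curvature of $\Lambda^j \ol E_i \otimes \ol L_W^{-1}$ is uniformly bounded. Hence
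\[
dd^c \log |\sigma_W| \wedge \omega^{n-1} \geq -O(1)\, \omega^n.
\]
Since $\sup \log|\sigma_W| = 0$, Green's formula bounds $\int_{X_v} \log |\sigma_W|\, \omega^n$ from below. So there is a fixed $\delta>0$ such that $|\sigma_W| \geq 2\delta$ on a set containing at least half of the volume of $X_v$.

Choose a compact subset $\Omega \subset X_v \setminus Z$ containing more than half of the volume. Near $\Omega$ there are local unitary frames with uniformly bounded connection matrices. In these frames $\sigma_W$ and $\bar\partial \sigma_W$ are uniformly bounded, so the functions $|\sigma_W|$ are equicontinuous by the interior estimate for $\bar\partial$. Let $\mathcal U_v$ be a finite cover of $\Omega$ by open sets on which they all oscillate by at most $\delta$.
\end{proof}

\subsection{The choice of a curve}

For each $i$, choose a filtration of $E_{i,\ol K}$ that refines the generic HN filtration and has torsion-free slope stable quotients, each with the slope of the HN piece containing it. We call these quotients the \emph{stable factors} of $E_i$. By (B2) they form a bounded family. Let $\mathcal L$ be the bounded set of line bundles $\det G_1 \otimes \cdots \otimes \det G_t$, where $G_1, \dots, G_t$ are some of the stable factors of one $E_i$, together with all of their Galois conjugates.

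Let $\cB$ be the fiberwise bounded set consisting of the bundles $\Lambda^j E_i \otimes L_W^{-1}$ and $E_i^\vee \otimes E_{i'}$. Fix $m$ such that $\cG^\vee(m)$ is globally generated for every $\cG \in \cB$. Let $\cB'$ be the bounded set of bundles on $X_{\ol K}$ consisting of $H^m$, the members of $\cB$, and
\[
\Lambda^j E_i \otimes L^{-1}, \qquad \Lambda^{j-1} E_i \otimes \Lambda^{j+1} E_i \otimes L^{-2}, \qquad \Lambda^2(\Lambda^j E_i) \otimes (L \otimes L')^{-1}
\]
for $L, L' \in \mathcal L$.

\begin{lemma} \label{lemma:curve}
After passing to a subsequence, there is a smooth complete intersection curve $C \subset X_K$, cut out by sections of $H^{a_1}, \dots, H^{a_{n-1}}$, such that:
\begin{enumerate}[(C1)]
\item $H^0(X_{\ol K}, \cG) \to H^0(C_{\ol K}, \cG)$ is bijective for all $\cG \in \cB'$;
\item for each $v$, the curve $C_v$ avoids $Z$ and meets every member of $\mathcal U_v$;
\item the stable factors of every $E_i$ are locally free along $C_{\ol K}$ and restrict to stable bundles on it.
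\end{enumerate}
\end{lemma}
\begin{proof}
By Serre duality and boundedness, $H^t(\cG(-a)) = 0$ for $t<n$, all $\cG \in \cB'$ and all $a \gg 0$. The Koszul complex shows that (C1) holds for every complete intersection curve of sufficiently large degrees. We take $0 \ll a_1 \ll \cdots \ll a_{n-1}$, and let $P$ be the affine space $\prod_j H^0(X_K,H^{a_j})$.

The condition that a complete intersection passes through a given point has real codimension $2n-2$ in $P(\bC)$. Since $Z$ has Hausdorff dimension at most $2n-4$, the curves that avoid $Z$ form a dense open subset. For large degrees there is a smooth complete intersection passing through one chosen point in each member of $\mathcal U_v$, and all nearby curves meet these open sets. So (C2) holds on a nonempty open subset of $P(\bC)$ for each $v$. It suffices to consider one embedding in each conjugate pair. Because $K$ is totally imaginary, weak approximation shows that the points of $P(K)$ satisfying (C2) are Zariski dense.

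For each $i$, repeated use of (B3) shows that (C3) holds on a nonempty Zariski open subset of $P_{\ol K}$. The condition is open in flat families, and the stable factors form a bounded family. Hence the locus where it fails for $E_i$ lies in a hypersurface of degree bounded independently of $i$. Choose finitely many points of $P(K)$ that satisfy (C2) and do not all lie on a hypersurface of that degree. One of them works for infinitely many $i$.
\end{proof}

Let $Y_0$ be the normalization of the closure of $C$ in $X$. It is an arithmetic surface, polarized by the pullback of $\ol H$. Let $Y \to Y_0$ be a desingularization and let $f : Y \to X$ be the induced morphism. Put $a = a_1 \cdots a_{n-1}$. From here on, constants may depend on $f$ and on the sequence, but not on $i$ or $W$. By (C2), the restrictions of the bundles $\ol E_i$ and $\Lambda^j \ol E_i \otimes \ol L_W^{-1}$ to $C(\bC)$ are tame.

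\subsection{Comparison of arithmetic degrees}

\begin{lemma} \label{lemma:numbers}
We have $\hD(f^* \ol E_i) = a\, \hD(\ol E_i) + O(1)$, and
\[
\hc_1(f^*\ol L_W) \cdot f^*\ol H = a\, \hc_1(\ol L_W) \cdot \ol H^n + O(1).
\]
\end{lemma}
\begin{proof}
The class $a\, \hc_1(\ol H)^{n-1}$ is represented by an arithmetic cycle $(f_*[Y] + V, g)$, where $V$ is a vertical $\bQ$-cycle and $g$ is a Green current for $C(\bC)$. For $x \in \widehat{\mathrm{CH}}{}^2(X)_\bQ$ with curvature form $\omega(x)$, we have \cite[\S 2.3]{BGS}
\[
a\, x \cdot \ol H^{n-1} = \hdeg (f^* x) + x \cdot V + \frac12 \int_{X(\bC)} g \wedge \omega(x).
\]
Take for $x$ the discriminant class of $\ol E_i$, or the class $\hc_1(\ol L_W)\, \hc_1(\ol H)$. In both cases $x \cdot V$ is bounded, by fiberwise boundedness. In the second case only finitely many forms $\omega(x)$ occur. It remains to bound the integral in the first case, where $|\omega(x)| = O(|F_{h_i}|^2)$.

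By Hodge theory, one Green current for $C(\bC)$ is obtained by applying a pseudodifferential operator of order $-2$ to the current of integration. Any other differs from it by a smooth form and by $\partial$- and $\bar\partial$-exact currents, and the latter do not affect the integral. So we may assume that $g$ is smooth outside $C(\bC)$ and has coefficients in $L^{1+1/(2n)}$. On a fixed neighborhood of $C(\bC)$, the curvature $F_{h_i}$ is bounded in $L^{4n+2}$, and H\"older's inequality bounds that part of the integral. On the complement $g$ is bounded, and $F_{h_i}$ is bounded in $L^2$.
\end{proof}

Next we show that restricting a section to $Y$ cannot make it much smaller at any place.

\begin{lemma} \label{lemma:content}
\leavevmode
\begin{enumerate}[(a)]
\item There are integers $m_D \geq 0$, indexed by the vertical prime divisors of $Y$ and almost all zero, with the following property. If $\cG \in \cB$, the divisor $D$ lies over $\fp$, and $\sigma \in H^0(X,\cG) \otimes \cO_{K,\fp}$ is not divisible by $\fp$, then $\ord_D(f^*\sigma) \leq m_D$.
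\item The integrals $\int_{C(\bC)} \log |\sigma_W| \, \omega$ are bounded below.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Since $\cG^\vee(m)$ is globally generated, some homomorphism $\cG \to H^m$ sends $\sigma$ to a section that is not divisible by $\fp$. It therefore suffices to treat the single bundle $H^m$. By (C1), the map $H^0(X,H^m) \to H^0(Y,f^*H^m)$ is injective. For almost all $\fp$, the fiber $Y_\fp$ is integral and this map is injective modulo $\fp$, so we can take $m_D = 0$. For any $\fp$, the map stays injective after completion at $\fp$, and $C$ stays integral. Hence $\ord_D \circ f^*$ is finite and locally constant on the compact set of primitive vectors in the completed lattice, and so it is bounded.

(b) Suppose that the integrals over some $C_v$ tend to $-\infty$ along a sequence. In the frames provided by tameness, the sections are uniformly bounded holomorphic vector-valued functions. By Montel's theorem we may assume that they converge on each disc. On overlaps the limits have comparable norms. By Lemma \ref{lemma:opens} and (C2), some limit is nonzero. Since $C_v$ is connected, none of the limits vanishes identically. The logarithms of the norms are then bounded in $L^1_{\mathrm{loc}}$ on each disc, which is a contradiction.
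\end{proof}

By (C3), the generic HN filtration of $E_i$ restricts to the HN filtration $W'_\bullet$ of $E_i|_C$. Call a subbundle $W' \subset E_i|_C$ \emph{critical} if, for some $k$, we have $W'_{k-1} \subsetneq W' \subseteq W'_k$ and $\mu(W'/W'_{k-1}) = \mu(W'_k/W'_{k-1})$. We identify subbundles on $C$ with their generic stalks, so $W'$ has an arithmetic degree in $f^* \ol E_i$.

\begin{prop} \label{prop:critical}
The arithmetic degrees of critical subbundles are bounded above.
\end{prop}
\begin{proof}
Let $W'$ be critical of rank $j$. By (C3) and the Jordan--H\"older theorem for semistable bundles, $\det W' \cong L|_C$ over $\ol K$ for some $L \in \mathcal L$. So $W'$ defines a nowhere vanishing section of $\Lambda^j E_i \otimes L^{-1}$ on $C_{\ol K}$. By (C1), it extends to a section $\sigma$ on $X_{\ol K}$.

The Pl\"ucker relations for $\sigma$ form a section of $\Lambda^{j-1} E_i \otimes \Lambda^{j+1} E_i \otimes L^{-2}$. This section vanishes on $C_{\ol K}$, so it is zero by (C1). Thus $\sigma$ defines a subspace $W$ of the generic stalk of $E_{i,\ol K}$. For any Galois conjugate $\sigma'$ of $\sigma$, the section $\sigma \wedge \sigma'$ vanishes on $C_{\ol K}$, and hence everywhere. So $W$ is defined over $K$.

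Every divisor of $X_{\ol K}$ meets $C_{\ol K}$, so $\sigma$ vanishes along no divisor. It follows that $\deg W' = a \deg W$. Since $\mu(W') \geq \mu(E_i|_C)$, we get $\mu(W) \geq \mu(E_i)$. Over $\ol K$, the pair $(L,\sigma)$ is therefore isomorphic to $(L_W,\sigma_W)$.

On a modification of $Y$, the section $f^*\sigma_W$ is a section of $\det W' \otimes f^* L_W^{-1}$ with no zeros on the generic fiber. By \eqref{eq:section},
\[
\hdeg W' = \hc_1(f^* \ol L_W) \cdot f^*\ol H + \sum_D \ord_D(f^*\sigma_W)\, h_{\ol H}(D) - \int_{C(\bC)} \log |\sigma_W|\, \omega ,
\]
where $D$ runs over the vertical prime divisors of $Y$. The first term is bounded above by \eqref{eq:LW} and Lemma \ref{lemma:numbers}. The other two are bounded above by Lemma \ref{lemma:content}.
\end{proof}

\subsection{Proof of the restriction theorem}

\begin{proof}[Proof of Theorem \ref{thm:restriction}]
\textit{Proof of (a).} The sequence $f^*\ol E_i$ has fixed determinant, and it is fiberwise bounded and tame. Its discriminants are bounded above by Lemma \ref{lemma:numbers}. We must bound $\hI(f^* \ol E_i)$.

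Let $\ol G_k$ be the graded pieces of the generic HN filtration $W'_\bullet$ of $f^* \ol E_i$. The polarization has degree $ad$ on $C$, so Theorem \ref{thm:bog} gives
\[
\sum_k \frac{\hD(\ol G_k)}{r_k} + \frac{2}{ad} \sum_k (\mu_k - \mu_{k+1}) \big(-\htau(W'_k)\big) \leq \frac{\hD(f^* \ol E_i)}{r}.
\]
Each $W'_k$ is critical, and the coefficients $\mu_k - \mu_{k+1}$ lie between two positive constants. By Propositions \ref{prop:gss} and \ref{prop:critical}, every term on the left is bounded below. Hence every term is bounded. Thus $\hD(\ol G_k)$, $\hdeg W'_k$ and $\hmu(\ol G_k)$ are all bounded.

Now consider a step $U$ in the arithmetic HN filtration of $\ol G = \ol G_k$, with $0 \neq U \neq G$. Let $\gamma>0$ be the drop in slope at this step. If $\mu(U) < \mu(G)$, then $\gamma$ is bounded by Corollary \ref{cor:gaps}. Otherwise the preimage of $U$ in $E_i|_C$ is critical. Then $\hdeg U$ is bounded above, by Proposition \ref{prop:critical} and the bound on $\hdeg W'_{k-1}$. With $\rho = \dim U$, we have
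\[
\hdeg U - \rho\, \hmu(\ol G) = \frac{\rho (r_k - \rho)}{r_k} \big( \hmu(U) - \hmu(G/U) \big) \geq \frac{\gamma}{2},
\]
so $\gamma$ is bounded in this case too. It follows that each $\hmu_{\max}(\ol G_k)$ is bounded above, and hence so is $\hmu_{\max}(f^*\ol E_i)$.

\smallskip
\noindent\textit{Proof of (b).} Let $\psi : f^* E_{i'} \to f^* E_i$ be an isomorphism. By (C1), both $\psi|_C$ and its inverse extend uniquely to $X_K$, and the extensions are mutually inverse. Denote the first extension by $\phi$.

Let $\varpi$ be a uniformizer at $\fp$. Suppose that $t>0$ is minimal such that $\varpi^t \phi$ is integral at $\fp$. Since $f^*\phi = \psi$ is integral, Lemma \ref{lemma:content}(a) gives $t \leq m_D$ for any $D$ over $\fp$. The same holds for $\phi^{-1}$. So there is an integer $e \geq 1$, independent of $i'$, with
\[
e E_i \subset \phi(E_{i'}) \subset e^{-1} E_i .
\]
Choose $m'$ such that all $E_{i'}(m')$ are globally generated. Then $\phi(E_{i'})$ is determined by a subgroup of the finite group $e^{-1} H^0(E_i(m'))/ e H^0(E_i(m'))$.
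\end{proof}

\section{Finiteness theorems} \label{sec:finite}

In this section we treat controlled sequences on arithmetic surfaces, and then deduce Theorems \ref{thm:A} and \ref{thm:C}.

\subsection{Arithmetic surfaces}

\begin{prop} \label{prop:surface}
Every controlled sequence $(\ol E_i)$ on $Y$ has a subsequence whose underlying vector bundles are all isomorphic.
\end{prop}
\begin{proof}
\textit{Smoothing the metrics.} The transition matrices between the frames provided by tameness are holomorphic and uniformly bounded, and so are their inverses. The determinants of the frames are bounded local sections of one fixed line bundle. After passing to a subsequence and shrinking the discs, all of these converge together with their derivatives.

Glue the standard metrics of the frames with a fixed partition of unity, and rescale by a function to restore the given metric on the determinant. We obtain metrics $h_i'$, which we may take to be invariant under conjugation. The bundles $(E_i,h'_i)$ converge smoothly to a Hermitian holomorphic bundle $E_\infty$ on $Y(\bC)$. Write $h_i = h'_i e^{s_i}$. Then $s_i$ is trace-free and bounded in $C^1$. By (A4) and \eqref{eq:section}, replacing $h_i$ with $h_i'$ changes $\hD$ and $\hI$ by bounded amounts, so we make this replacement.

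After tensoring with a fixed Hermitian line bundle, we may assume that every $E_i$ is globally generated, that $H^1(Y,E_i) = 0$, and that $H^1(Y(\bC),E_\infty) = 0$. Let $V_i$ be the $\bZ$-lattice $H^0(Y,E_i)$ with the $L^2$ norm. Its rank is independent of $i$.

\smallskip
\noindent\textit{The covolume of $V_i$.} The arithmetic Riemann--Roch theorem \cite{GS92} states that the degree of $\det V_i$ for the Quillen metric equals $\hdeg \hch_2(\ol E_i)$ plus terms that depend only on the rank and on $\det \ol E_i$. So this degree is $-\hD(\ol E_i)/2r$ plus a constant, and it is bounded below.

The Quillen and $L^2$ metrics differ by the regularized determinant of $\bar\partial \bar\partial^*$. These operators converge smoothly to an invertible operator, because $H^1(E_\infty) = 0$. Hence their determinants converge to a positive number \cite{Qui}. We conclude that the covolume of $V_i$ is bounded above.

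\smallskip
\noindent\textit{Small generators.} A nonzero $s \in V_i$ spans a line $W \subset E_{i,\eta}$. By \eqref{eq:section},
\[
-\int_{Y(\bC)} \log |s| \, \omega \leq \hdeg W \leq \hmu_{\max}(\ol E_i) \leq O(1).
\]
By Jensen's inequality, $\|s\|_{L^2}$ is bounded below by a positive constant. Minkowski's second theorem now shows that $V_i$ has a basis of bounded $L^2$ norm. By tameness and the mean value inequality, this basis is also bounded in the supremum norm.

The $r$-fold wedge products of the basis vectors are elements of bounded norm in the fixed lattice $H^0(Y,\det E_i)$. So they are independent of $i$ along a subsequence. The basis generates $E_i$, and these wedge products are the Pl\"ucker coordinates of the resulting morphism from $Y$ to a Grassmannian. They therefore determine $E_i$ up to isomorphism.
\end{proof}

\subsection{Boundedness in arbitrary dimension}

\begin{thm} \label{thm:finite}
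Let $X$ be a regular polarized arithmetic variety, and fix $r$ and $c$. Up to isomorphism and tensoring with line bundles, only finitely many vector bundles of rank $r$ on $X$ admit a Hermitian metric with $\hI \leq c$ and $\hD \leq c$.
\end{thm}
\begin{proof}
The group $\Pic(X)$ is finitely generated \cite{Kahn}, so $\Pic(X)/r\Pic(X)$ is finite. After tensoring with Hermitian line bundles, we may therefore assume that the Hermitian determinant is fixed. It suffices to show that the bundles underlying the members of $\cS(c)$ fall into finitely many isomorphism classes.

\smallskip
\noindent\textit{Proof when $K$ is totally imaginary.} Suppose that $(\ol E_i)$ is a sequence in $\cS(c)$ with pairwise nonisomorphic underlying bundles. By Proposition \ref{prop:flow}, after changing the metrics and enlarging $c$ we may assume that $\sup |M(h_i)| \leq c$. Choose a subsequence and a morphism $f : Y \to X$ as in Theorem \ref{thm:restriction}. By Proposition \ref{prop:surface}, infinitely many of the $f^*E_i$ are isomorphic. This contradicts Theorem \ref{thm:restriction}(b).

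\smallskip
\noindent\textit{Proof when $K$ has a real place.} Choose a prime number $\ell \equiv 3 \pmod 4$ above which $X$ is smooth, and set $K' = K(\sqrt{-\ell})$. The extension $K'/K$ is unramified at the finite places not dividing $\ell$. So $X' = X \otimes_{\cO_K} \cO_{K'}$ is regular. Base change doubles $\hD$ and all arithmetic degrees.

Let $\ol E \in \cS(c)$, and let $W \subset E_\eta \otimes_K K'$ be a subspace with Galois conjugate $W^*$. The subspaces $W + W^*$ and $W \cap W^*$ are defined over $K$. By \eqref{eq:super}, on $X'$ we have
\[
2\, \htau(W) \leq \htau(W + W^*) + \htau(W \cap W^*) \leq 4rc.
\]
Hence $\hI(\ol E_{X'}) \leq 2rc$. By the first case, the bundles $E_{X'}$ fall into finitely many isomorphism classes.

The bundle $E$ is a direct summand of the pushforward $\cG$ of $E_{X'}$ to $X$. It remains to see that a vector bundle $\cG$ has finitely many direct summands up to isomorphism. These correspond to the direct summands of the free module of rank one over the ring $R = \operatorname{End}(\cG)$, which is finite and flat over $\bZ$. Let $J$ be the intersection of $R$ with the radical of $R \otimes \bQ$. Since $J$ is nilpotent, a finitely generated projective $R$-module is determined by its reduction modulo $J$. The ring $R/J$ is an order in a semisimple $\bQ$-algebra, so the Jordan--Zassenhaus theorem gives the required finiteness.
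\end{proof}

\subsection{The Northcott property}

\begin{thm} \label{thm:northcott}
Let $X$ be a regular polarized arithmetic variety, and fix $r$ and $c$. Up to isomorphism and tensoring with line bundles, only finitely many generically stable vector bundles of rank $r$ on $X$ admit a Hermitian metric with $\hD \leq c$.
\end{thm}
\begin{proof}
By Corollary \ref{cor:gaps}, such a metric satisfies $\hI \leq dc/2$. Now apply Theorem \ref{thm:finite}.
\end{proof}

In particular, the numbers $\inf_h \hD(E,h)$, for generically stable $E$ of rank $r$, form a closed discrete subset of $[0,\infty)$. Our last example shows that generic stability cannot be weakened to generic semistability. It also shows that the hypothesis on $\hI$ cannot be omitted from Theorem \ref{thm:finite}.

\begin{example} \label{ex:extensions}
Let $K = \bQ$, and suppose that $x \in H^1(X,\cO_X)$ is not torsion. For $m \geq 1$, let
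\[
0 \to \cO_X \to E_m \to \cO_X \to 0
\]
be the extension with class $mx$. Each $E_m$ is generically semistable with trivial determinant. The subbundle $\cO_X$ is generated by $H^0(X,E_m)$, so an isomorphism $E_m \cong E_{m'}$ forces $m = m'$. Since $\Pic(X)[2]$ is finite, these bundles form infinitely many classes up to twist.

Choose a smooth splitting on $X(\bC)$, compatible with conjugation, and declare it orthogonal. Give the quotient the trivial metric, and give the subbundle the constant metric $|1| = t$. The first Chern classes of both line bundles are multiples of $\ol T$, so their products vanish. By (A1), $\hD(E_m,h)$ is a constant multiple of the squared norm of the second fundamental form, which is $O_m(t^2)$. Hence $\inf_h \hD(E_m,h) = 0$ for every $m$.
\end{example}

\end{document}
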